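# The Burning Number Conjecture holds for all sufficiently large graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large connected graph on $n$ vertices has burning number at most $\lceil\sqrt n\rceil$. Paths attain this bound. The best previous general bound was $(1+o(1))\sqrt n$, due to Norin and Turcotte.

## 1. Introduction

A graph is *$k$-burnable* if its vertices can be covered by balls with distinct radii from $\{0,1,\dots,k-1\}$. The burning number $b(G)$ is the least such $k$. Bonato, Janssen and Roshanbin [3] showed that $b(P_n)=\lceil\sqrt n\rceil$. Their *Burning Number Conjecture* says that $b(G)\le\lceil\sqrt n\rceil$ for every connected graph $G$ on $n$ vertices.

**Previous results.** The bound $2\lceil\sqrt n\rceil-1$ of [3] was improved to $\sqrt{12n/7}+3$ by Bessy et al. [2], to $\sqrt{3n/2}+O(1)$ by Land and Lu [6], and to $\sqrt{4n/3}+O(1)$ by Bastide et al. [1]. The best known bound for large $n$ is that of Norin and Turcotte [9]:
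$$b(G)\le(1+o(1))\sqrt n .$$
Wu and Lu [12] recently proved an exact fractional version for metric trees, conjectured in [9]. As they note, it leaves the discrete problem open. The exact bound was known for special classes, including spiders [4], large graphs of minimum degree at least four [1], and trees with at most $\lfloor\sqrt{n-1}\rfloor$ vertices of degree two [8].

**New result.** We remove the error term.

**Theorem 1.** *There is an $n_0$ such that every connected graph $G$ on $n\ge n_0$ vertices satisfies $b(G)\le\lceil\sqrt n\rceil$.*

In particular, $b(G)\le\sqrt n+O(1)$ for all connected graphs, and the conjecture has at most finitely many counterexamples. We do not compute $n_0$, and we do not settle the conjecture for $n<n_0$.

**Outline.** In Section 3, linear programming duality attaches a measure to a large counterexample. We show that the maximum mass of a ball is either asymptotically proportional to its radius or asymptotically constant. In the first case the tree consists mostly of long paths (Section 4). In the second it consists mostly of about $\sqrt n$ pendant paths of length about $\sqrt n$ (Section 5). In both cases we construct an exact cover. The second case is also tight: the spider with $k$ legs of length $k$ has $k^2+1$ vertices and is not $k$-burnable [11].

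## 2. Preliminaries

We write $|Q|$ for the number of vertices of a tree $Q$, and $B(x,r)$ for a closed ball. A tree with at most $2r+1$ vertices is covered by one ball of radius $r$.

A *metric tree* $X$ is a finite tree whose edges are real intervals. Its total length is $\|X\|$. A subset of diameter $D$ lies in a ball of radius $D/2$. A *branch at $v$* is the closure of a component of $X\setminus\{v\}$. A *decomposition* of $X$ is a cover by closed subtrees whose lengths sum to $\|X\|$.

We use four results of Norin and Turcotte [9].

* **(NT1)** (Theorem 1.2.) Connected $n$-vertex graphs satisfy $b(G)\le(1+o(1))\sqrt n$.
* **(NT2)** (Lemma 2.6.) If $0<l\le\|X\|$, then $X$ decomposes into subtrees with lengths in $[l,3l]$.
* **(NT3)** (Lemma 3.3.) Suppose $\|K\|\ge l>0$ and $K$ decomposes into two subtrees of length at most $l$. Then there are $\theta\le l/2$ and $S\in[\theta,2\theta]$ with $S+2\theta=\|K\|$ such that $K$ is covered by one ball of radius $S$, and also by two balls of radii $x$ and $S-x$ for each $x\in[\theta,S]$. (In their notation, $\theta=\|K\|/4+a$ and $S=\|K\|/2-2a$.)
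* **(NT4)** (Theorem 4.1.) If $\varepsilon,r>0$ and $\|X\|\ge24r/\varepsilon$, then $X$ has a random cover by balls in which the expected number of radii in any Borel set $A$ is at most $(1+\varepsilon)\|X\|r^{-2}\operatorname{Leb}(A\cap[0,r])$.

When we root a discrete tree, we attach an infinite *ray* above the root, so that ancestors always exist. The ray need not be covered, and a centre on it can be moved to the root. Let $A(z,r)$ be the ball of radius $r$ centred at the $r$-th ancestor of $z$.

The next two lemmas are classical; see Meir and Moon [7], Kolen [5] and Tamir [10].

**Lemma 2.1.** *Let $U$ be a set of vertices no deeper than $z$. For every ball $B\ni z$ there is a $t$ with $B\cap U=B(z,t)\cap U$. For $B=A(z,r)$ one can take $t=2r$.*

*Proof.* Let $B=B(x,r)$, and let $u$ be the lowest common ancestor of $x$ and $z$. Put $t=r-d(x,u)+d(z,u)\ge 2d(z,u)$. Descendants of $u$ in $U$ lie in both balls. Any other vertex $y$ lies in either ball exactly when $d(y,u)\le r-d(x,u)$. ∎

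**Lemma 2.2.** *Let a finite family of balls with nonnegative costs cover a vertex set $U$ in a tree. There is a measure $\mu$ on $U$ such that each ball has mass at most its cost, and some subfamily covering $U$ has cost at most $\mu(U)$.*

*Proof.* Let $z\in U$ be deepest, and let $\mu(z)$ be the least cost of a ball containing $z$. Subtract $\mu(z)$ from the cost of every ball containing $z$, and apply induction to $U-z$. Add to the resulting cover a ball of reduced cost zero containing $z$. By Lemma 2.1, we need to keep only one ball containing $z$. The original cost of the cover is then at most $\mu(U-z)+\mu(z)$. ∎

For the next two lemmas, let $v_0\dots v_d$ be a longest path of a tree $Q$. Let $Q_t$ be the component containing $v_t$ after the edges of this path are deleted, and let $h_t$ be its height measured from $v_t$. Then $h_t\le\min(t,d-t)$. Hence, for $r\le d$,
$$Q_t\subseteq B(v_r,r)\quad\text{whenever } t+h_t\le 2r. \tag{1}$$
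The following is a discrete relative of [9, Theorem 6.4].

**Lemma 2.3.** *Let $r,s\ge0$ be integers and $|Q|\le 2r+1+s$. Suppose some path misses at most $H$ vertices of $Q$, and $s+\min(s,H)\le2r+1$. Then a ball of radius $r$ covers $Q$ apart from a possibly empty subtree with at most $s$ vertices.*

*Proof.* We may assume $d>2r$ and $H=|Q|-d-1$. Then $d+H\le2r+s$, so $H<s$. Let $j$ be least with $j+h_j>2r$, and let $i$ be greatest with $d-i+h_i>2r$. Then
$$j-i\ge4r+2-d-2H\ge2r+2-s-H>0 .$$
So $Q_0\cup\dots\cup Q_i$ and $Q_j\cup\dots\cup Q_d$ are disjoint. By symmetry, assume the latter has $H'\le H/2$ vertices off the path. It induces a subtree with
$$d-j+1+H'\le d-2r+h_j+H'\le d-2r+H\le s$$
vertices, and $B(v_r,r)$ covers the rest by (1). ∎

Call $r$ *good* for $Q$ if a ball of radius $r$ covers $Q$, or covers $Q$ apart from a subtree with at most $|Q|-(2r+1)$ vertices.

**Lemma 2.4.** *For every integer $R\ge1$, at most $(R+\log_2R+1)/2$ of the radii $0,\dots,R$ are not good.*

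*Proof.* Put $H_t=\sum_{u<t}h_u$ and $h'_t=\min(h_t,2R+1-t)$. Since $h_t\le t$, we have $h'_t\le R$.

Suppose $r\le R$ is not good. Then $d>2r$. Take the least $t$ with $t+h_t>2r$. By (1), $B(v_r,r)$ covers $Q_0,\dots,Q_{t-1}$. These contain at least $t+H_t$ vertices and have connected complement. Therefore $2r\in[t+H_t,\ t+h'_t)$.

Let $t_1<\dots<t_j$ index the nonempty intervals of this form. Then $h'_{t_i}>H_{t_i}\ge\sum_{l<i}h'_{t_l}$. Thus $j\le\log_2R+1$, and the lengths of the intervals sum to at most $h'_{t_j}\le R$. They contain at most $(R+j)/2$ even integers. ∎

**Standing assumption.** Suppose Theorem 1 is false. Take spanning trees of counterexamples and add leaves. A subtree of a $k$-burnable tree is $k$-burnable, by moving each centre to the nearest vertex of the subtree. So for infinitely many $k$ there is

> a tree $T$ with exactly $k^2$ vertices that is not $k$-burnable.

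Fix such a sequence. All asymptotic notation refers to it, and error terms attached to a family of objects are uniform over that family. We pass to subsequences freely. In particular, any given nonnegative quantity may be assumed to be either $o(k)$ or $\Omega(k)$.

## 3. A dichotomy

View $T$ also as a metric tree with unit edges. For a measure $\mu$ on its vertices, define the nondecreasing function
$$c(r)=\max_x\mu(B(x,r)),$$
where $x$ ranges over all points of the metric tree.

**Lemma 3.1.** *There are a nonzero $\mu$ and $R_0=(1-o(1))k$ with $\int_0^{R_0}c\le(1+o(1))\mu(T)$.*

*Proof.* Let $q=\lfloor k^{1/10}\rfloor$ and $g=\lfloor k/(q+2)\rfloor$. By (NT2), decompose $T$ into $m\le\sqrt k$ pieces of length at most $3k^{3/2}$. For each piece, consider the covers of its vertices by vertex-centred balls of $T$ with radii in $\{g,2g,\dots,qg\}$. Each cover has a vector in $\mathbb Z^q$ counting its balls of each radius.

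Suppose we can choose a convex combination of these vectors for each piece so that their sum is at most $(g,\dots,g)$. A basic solution of this linear system has at most $m+q$ nonzero coefficients. So all but at most $q$ pieces use a single cover. In those covers, raise the radii equal to $ig$ to distinct integers in $[ig,(i+1)g)$. By (NT2), the other pieces are covered by $O(q\sqrt k)\le g$ balls of radius at most $k/2$. Give these distinct radii in $[(q+1)g,(q+2)g)$. Then $T$ is $k$-burnable, a contradiction.

By hyperplane separation, there are therefore costs $\gamma_i\ge0$ for the radii $ig$ such that the minimum covering costs of the pieces sum to more than $g\sum\gamma_i$.

Any cover of $T$ with these radii gives covers of the pieces. Each piece takes the balls whose centres lie in it alone. For each point it shares with another piece, it also takes a ball of radius $qg$ at its vertex nearest that point. This adds at most $2m$ balls in total. Hence every such cover of $T$ costs at least $(g-2m)\sum\gamma_i$.

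Lemma 2.2 now gives $\mu$ with $\mu(T)\ge(g-2m)\sum\gamma_i>0$ and $c(r)\le\gamma_i$ for $r\le ig-1$. Take $R_0=qg-1$, and note that $m=o(g)$. ∎

We next normalize. Divide lengths by $R_0$, call the resulting metric tree $X$, and scale $\mu$ so that $\mu(X)=\|X\|$. Any cover with radii $r_i$ satisfies $\mu(X)\le\sum c(r_i)$. So Lemma 3.1 and (NT4) give, for some positive $\varepsilon\to0$,
$$\int_0^1c\le1+\varepsilon^2,\qquad R^{-2}\int_0^Rc\ge1-\varepsilon^2\quad(0<R\le1).$$
Let $R\in(0,1]$ minimize $\Phi(R)=R^{-2}\int_0^R(c+\varepsilon)$. Then
$$1-\varepsilon^2+\varepsilon/R\le\Phi(R)\le1+\varepsilon^2+\varepsilon,$$
so $R\to1$ and $\Phi(R)\to1$. By minimality, $\int_a^Rc\le\Phi(R)(R^2-a^2)$ for $0\le a\le R$.

Now divide lengths by $R$ and masses by $R\Phi(R)$, keeping the names $X,\mu,c$. One unit of length in $X$ is $(1+o(1))k$ edges, and
$$\|X\|\sim k,\qquad\mu(X)\sim\|X\|,\qquad\int_a^1c\le1-a^2\quad(0\le a\le1). \tag{2}$$
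In particular, $c(a)\le1+a$ for $a<1$.

A *block* is a subtree of $X$ of length at least $2$ that decomposes into two subtrees of length less than $2$. Part (i) below is a dual counterpart of the theorem of Wu and Lu [12]. We give a direct proof.

**Lemma 3.2.**

(i) *Every subtree $Q$ of $X$ with $\|Q\|\ge2$ has $\mu(Q)\le\|Q\|$.*

(ii) *Let $K$ be a block, $v\in K$ and $0<\eta\le1/4$. If $K\subseteq B(v,2-4\eta)$, then*
$$\mu(K)+\eta\,\mu(B(v,2\eta)\setminus K)\le\|K\|.$$

*Proof.* Let $K$ be a block, and take $\theta<1$ and $S$ from (NT3). We construct a random cover of $K$ whose balls have expected total mass at most $\|K\|$.

If $S<1$, use one ball with radius $x$ uniform in $[S,1]$. By (2), its expected mass is at most $1+S<\|K\|$.

If $S\ge1$, use radii $x$ and $S-x$, with $x$ uniform in $[\theta,1]$. Since $S-\theta\le\theta$, the expected total mass is at most the mean of $c$ on $[\theta,1]$ plus its mean on $[S-1,\theta]$. With $\Gamma(a)=1-a^2-\int_a^1c\ge0$, this sum equals
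$$S+2\theta-\frac{\Gamma(\theta)}{1-\theta}+\frac{\Gamma(\theta)-\Gamma(S-1)}{\theta-S+1}.$$
It is at most $S+2\theta=\|K\|$, because $\theta-S+1\ge1-\theta$. This proves (i) for blocks.

For (ii), note that $x\ge1-\eta$ with probability at least $\eta$. In that event, move the centre of the ball of radius $x$ towards $v$ until it is within $1-3\eta$ of $v$. A point of $K$ from which the centre recedes stays within $(2-4\eta)-(1-3\eta)\le x$ of it. So $K$ remains covered, and now $B(v,2\eta)$ is covered too. This proves (ii).

Finally, consider a general $Q$. If it decomposes into two subtrees of length at least $2$, use induction on $\lceil\|Q\|\rceil$. Otherwise take a point at which all branches have length at most $\|Q\|/2$. They all have length less than $2$. Repeatedly merge two groups of branches if their total length is less than $2$. We end with $j\ge2$ groups, any two of which form a block. Summing over pairs gives $(j-1)\mu(Q)\le(j-1)\|Q\|$. ∎

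By Helly's selection theorem, we may assume that $c$ converges pointwise on $(0,1)$ to a nondecreasing function $\bar c$. By (2), $\int_0^1\bar c\le1$ and $\bar c(r)\le 1+r$.

**Proposition 3.3.** *Either $\bar c(r)=2r$ on $(0,1)$, or $\bar c(r)=1$ on $(0,1)$.*

*Proof.* Choose $\varepsilon\to0$ with $\mu(X)-(1-\varepsilon)\|X\|\to\infty$. Let the subtree $Y$ maximize $\mu(Y)-(1-\varepsilon)\|Y\|$. It exists because $\mu$ has finite support. Then $\mu(Y)\to\infty$, so $\|Y\|\to\infty$ by Lemma 3.2(i). By maximality,
$$\mu(Z)\ge(1-\varepsilon)\|Z\|\quad\text{for every union $Z$ of branches of $Y$ at one point.} \tag{3}$$

Root $Y$, and let $Y_u$ consist of $u$ and its descendants. Let $v$ be a deepest point with $\|Y_v\|\ge2$. Every downward branch at a point of the same depth as $v$ has length at most $2$. Let $K$ be a minimal union of downward branches at $v$ with length at least $2$. Then $K$ is a block.

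*Case 1: the height of $K$ tends to $2$.* Some downward branch at $v$ has length at most $2$ and height $2-o(1)$. For each fixed $r\in(0,1)$, it contains a point $u$ with $2r-o(1)\le\|Y_u\|\le2r$. By (3), $\bar c(r)\ge2r$. Since $\bar c$ is monotone and $\int\bar c\le1$, we get $\bar c(r)=2r$.

*Case 2: the height of $K$ is at most $2-4\eta$ for a fixed $\eta\in(0,1/4]$.* By (3) and Lemma 3.2(ii),
$$\mu(B(v,2\eta)\setminus K)=o(1). \tag{4}$$
Let $v(t)$ be the ancestor of $v$ at distance $t$, or the root if there is none. We claim that $\|Y_{v(t)}\|\to\infty$ for every fixed $t\in(0,\eta)$.

Otherwise this length is bounded along a subsequence. Then $v(t)$ is not the root, and only boundedly many side branches longer than $\eta$ leave the path from $v$ to $v(t)$. So there are $t_1<t_2$ in $[0,t]$ with $t_2-t_1=\Omega(1)$ and
$$Y_{v(t_2)}\setminus Y_{v(t_1)}\subseteq B(v,2\eta)\setminus K .$$
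By (3) and Lemma 3.2(i), the left side has mass at least $(1-\varepsilon)\|Y_{v(t_2)}\|-\|Y_{v(t_1)}\|\ge t_2-t_1-o(1)$. This contradicts (4) and proves the claim.

Let $t\to0$ slowly enough that $u=v(t)$ still has $\|Y_u\|\to\infty$. The ball $B(u,1-t)$ has mass at most $2$. The rest of $Y_u$ lies in downward branches at points of the same depth as $v$. By (3) and averaging, one such branch $Z$, at a point $w$, contains a closed set $Z^*$ with
$$\mu(Z^*)\ge(1-o(1))\|Z\|,\qquad d(w,Z^*)\ge1-2t .$$
Assume that $\|Z\|\to s\le2$ and $\operatorname{diam}Z^*\to2\delta$. Let $p,p'\in Z^*$ realize the diameter. The subtree spanned by $w,p,p'$ has length
$$\tfrac12\big(d(w,p)+d(w,p')+d(p,p')\big)\ge1+\delta-o(1).$$
Thus $s\ge1+\delta$ and $\delta\le1$. For $\delta<r<1$ we have $s\le\bar c(r)\le1+r$. Hence $s=1+\delta$, which also holds if $\delta=1$.

Consequently $Z$ lies within $o(1)$ of the spanned subtree, and $d(w,p),d(w,p')\to1$. So $Z^*$ lies within $o(1)$ of $\{p,p'\}$, and $\bar c\ge s/2$ on $(0,1)$. Therefore
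$$1\ge\int_0^1\bar c\ge\frac{\delta s}2+(1-\delta)s=1+\frac{\delta(1-\delta)}2 .$$
So $\delta\in\{0,1\}$. In both cases $\bar c\ge1$ on $(0,1)$, and hence $\bar c=1$. ∎

## 4. The case $\bar c(r)=2r$

### 4.1 Structure

By monotonicity and $c\le2$, there is a positive $\xi\to0$ with $c(r)\le2r+\xi$ on $[0,1)$. Together with Lemma 3.2(i), this gives $\mu(Q)\le\|Q\|+\xi$ for every subtree $Q$ of $X$.

**Lemma 4.1.** *If a subtree $P$ of $X$ has diameter $O(1)$ and $\mu(P)\ge(1-o(1))\|P\|$, then $P$ contains a path of length $\|P\|-o(1)$.*

*Proof.* First let $\|P\|=O(1)$. Suppose some point $x$ has three branches in $P$ of height at least a fixed $\alpha\in(0,1/2)$. Then $P\cap B(x,\alpha)$ has length at least $3\alpha$. The components of $P\setminus B(x,\alpha)$ of length at most $\sqrt\xi$ lie in $B(x,\alpha+\sqrt\xi)$, and there are $O(1/\sqrt\xi)$ others. So $\mu(P)\le2\alpha+\|P\|-3\alpha+o(1)$, a contradiction.

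Hence $P$ lies within $o(1)$ of a longest path $I$. It is covered by $O(1)$ balls whose radii are below $1$ and sum to $\|I\|/2+o(1)$. Thus $\mu(P)\le\|I\|+o(1)$, as required.

If $\|P\|\to\infty$, apply (NT2) with a constant $l>\operatorname{diam}P+1$. Some piece satisfies the hypothesis of the lemma, and it contradicts the bounded case. ∎

Partition $V(T)$ into subtrees, called *parts*, each with at least $1000k$ vertices and diameter $O(k)$. To do this, root $T$ and repeatedly remove a deepest vertex having at least $1000k$ remaining descendants, together with those descendants. Merge any final remainder with an adjacent part.

In $X$, each part has mass at most its length, and the masses sum to $(1-o(1))\|X\|$. So, apart from parts with $o(k^2)$ vertices in total, all parts satisfy the hypothesis of Lemma 4.1. Call the exceptional parts *dirty* and the others *clean*. Each clean part has $O(k)$ vertices and a path missing at most $H=o(k)$ of them.

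Call $2r+1$ the *size* of a ball of radius $r$. The available sizes $1,3,\dots,2k-1$ sum to $k^2$. We will cover each part $P$ with sizes summing to exactly $|P|$.

### 4.2 Dirty parts

We use only sizes at least $k/10$ on dirty parts, so they consume $o(k)$ sizes altogether. By Lemma 2.4 with $R=\lfloor k/5\rfloor$, every tree has at least $k/20-o(k)$ good radii with sizes in $[k/10,k/2]$.

For a dirty part $P$, maintain a budget $\beta$, initially $|P|$, and a subtree with at most $\beta$ vertices containing all uncovered vertices of $P$. Repeatedly use an unused size in $[k/10,k/2]$ that is good for this subtree, and subtract it from $\beta$. Each step changes the parity of $\beta$, so we reach an even $\beta\in(k,2k]$.

Now choose an unused good size $s\in[k/10,k/2]$ such that $\beta-s$ is also unused. The two distinct sizes $s$ and $\beta-s$ finish the cover of $P$.

### 4.3 Clean parts

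Let $P_1,\dots,P_m$ be the clean parts, so $m=\Omega(k)$ and $m\le k/1000$. The unused sizes sum to $\sum|P_i|$. A *couple* is a pair $\{s,2k-s\}$ of unused sizes with $s<k-H$. Only $o(k)$ unused sizes belong to no couple. Assign these to distinct clean parts.

For $i=1,\dots,m-1$ in turn, split at most three couples between $P_i$ and $P_{i+1}$, so that the total size assigned to $P_i$ is congruent to $|P_i|$ modulo $2k$. This is possible for the following reason. One couple, if needed, makes the missing residue even. A nonzero even residue has $k$ ordered representations as a sum of two odd residues. All but $12m+o(k)$ of these use members of two different remaining couples.

The congruence for $P_m$ then holds automatically. Each $P_i$ has received at most seven sizes. They total $|P_i|-2ka_i$ for an integer $a_i$ with $1\le a_i=O(1)$, and exactly $\sum a_i$ couples remain.

List the vertices of $P_i$ along its long path, following each path vertex by the vertices hanging from it. Call a cut in this list *valid* if the next vertex is on the path. At most $H$ cuts are invalid, and valid cuts divide $P_i$ into subtrees. Given a couple $\{s,2k-s\}$, cut the list into segments of lengths
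$$s,\quad\text{the sizes already assigned to }P_i,\quad\underbrace{2k,\dots,2k}_{a_i-1},\quad 2k-s .$$
There are $O(1)$ cuts, each at position $s$ plus a number independent of $s$. So all cuts are valid for all but $O(H)=o(k)$ couples. Choose such a couple for each part, using distinct couples.

Each segment of odd length is covered by one ball of that size. The remaining couples are exactly as numerous as the segments of length $2k$. Any couple covers any such segment, by Lemma 2.3 with $2r+1=2k-s$. Thus $T$ is $k$-burnable, a contradiction.

## 5. The case $\bar c(r)=1$

From now on, distances are measured in edges of $T$.

### 5.1 Legs

A *leg* is a component of $T$ minus an edge that has $k-o(k)$ vertices and contains a path of length $k-o(k)$ starting at the end of the deleted edge. That end is its *top*.

For every fixed $r<1$, covering $T$ by balls of radius $\lfloor rk\rfloor$ takes at least $(1-o(1))k$ balls, since $\mu(X)\sim k$ and $\bar c=1$. The same therefore holds for some radius $\sigma=k-o(k)$. Root $T$ arbitrarily, and repeatedly cover a deepest uncovered vertex $z$ by $A(z,\sigma)$. By Lemma 2.1, this produces at least $(1-o(1))k$ vertices $z$ whose balls $B(z,\sigma)$ are disjoint.

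Each of these balls contains a path of length $\sigma$ from its centre. Since $|T|=k^2$, all but $o(k)$ of the balls have at most $h=o(k)$ vertices off that path. In such a ball, delete the $(\sigma-h)$-th edge of the path. The component containing the centre cannot leave the ball, so it is a leg.

We have found $(1-o(1))k$ disjoint legs. Re-root $T$ at the outside neighbour of the top of one leg $L_0$. Every leg now consists of its top and all descendants of its top.

### 5.2 A preliminary cover

Put $r_0=\lceil0.8k\rceil$, $C=2000$ and $\rho_j=k-1-Cj$. Start with $F=0$. While $T$ is not covered, select a deepest uncovered vertex $z$ and do the following.

* Suppose an earlier *tip* $z'$ has $d(z,z')\le2\rho_{F+1}$, and the lowest common ancestor of $z$ and $z'$ is within $1.2k$ of $z'$. Then *upgrade* the ball of one such $z'$ to $A(z',\rho_{F+1})$, call $z$ a *witness*, and increase $F$ by one.
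* Otherwise call $z$ a *tip* and give it the ball $A(z,r_0)$.

In the first case, Lemma 2.1 shows that the old radius of the ball of $z'$ was less than $\rho_{F+1}$. So that ball had not been upgraded before, and the new ball contains both the old ball and $z$.

At the end there are $F$ witnesses and, say, $N$ tips. Put $\rho=\rho_{F+1}$. For a witness $z$, let $W(z)$ be the upward path with $\lceil0.3k\rceil$ vertices starting at $z$.

**Lemma 5.1.**

(a) *If two tips have a common ancestor at distances $a,a'\le1.2k$ from them, then $a+a'>2\max(r_0,\rho)$.*

(b) *The paths $W(z)$ are pairwise disjoint. They avoid every upward path of length at most $1.2k$ starting at a tip.*

(c) *A leg contains at most one selected vertex. A tip in a leg is a deepest vertex of that leg.*

(d) *All but $o(k)$ legs contain a tip. There are only $o(k)$ other tips, and $F=o(k)$.*

(e) *Every tip has depth at least $k-o(k)$.*

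*Proof.* By Lemma 2.1, every selected vertex is at distance more than $2r_0$ from all earlier tips. Together with the selection rule, this gives (a).

(b) The same distance bound separates $W(z)$ from the paths of earlier tips. Suppose $z$ caused the upgrade at $z'$, and let $u$ be their lowest common ancestor. Then $d(z,u)>0.4k$. After the upgrade, every descendant of $u$ is covered: those deeper than $z$ already were, and the others are within $d(z,z')$ of $z'$, so Lemma 2.1 applies. Later selected vertices are therefore not below $u$, and their upward paths avoid $W(z)$.

(c) Selecting a tip in a leg covers the whole leg, by Lemma 2.1. If the first vertex selected in a leg is a witness, then the vertex $u$ in the proof of (b) is above the leg, so again the whole leg is covered. Before the first selection in a leg, all balls are centred outside it. Such a ball covers the whole leg if it covers a deepest vertex. This gives the second assertion.

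(d) A leg with no tip lies in a single ball centred outside it. That ball has radius $k-o(k)$, so it is upgraded. Suppose there are $\Omega(k)$ such legs. Deleting them leaves a tree with $(1-\Omega(1))k^2$ vertices. By (NT1), it is covered with distinct radii below $(1-\Omega(1))k$. Upgraded balls have distinct radii, so $T$ is $k$-burnable, a contradiction.

Hence only $o(k^2)$ vertices of $T$ lie outside the legs containing tips. The other selected vertices have upward paths with $\lceil0.3k\rceil$ vertices, which avoid these legs and are disjoint by (a) and (b). The paths use at most $k$ ray vertices. So there are $o(k)$ of them.

(e) Let $z'$ be the tip whose ball first covers a deepest vertex $y$ of $L_0$. Then $z'$ is at least as deep as $y$. Either $z'\in L_0$, or the centre of that ball is within $o(k)$ of the root. So $z'$ has depth $k+o(k)$. For any other tip of depth at most $1.2k$, apply (a) to it and $z'$ at the root, using $\rho=k-o(k)$. ∎

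Set
$$e=k-N,\qquad\Lambda=|e|+F+1=o(k),\qquad\lambda=k+e-F .$$
Note that $\rho=k-O(\Lambda)$. Keep as legs only those containing a tip whose ball was not upgraded. There are still $(1-o(1))k$ of them. Move each top $o(k)$ steps towards its tip, so that every leg has at most $k-\Lambda$ vertices.

The *territory* of a leg is the leg together with the ball of radius $0.7k$ about its top. It contains the ball of the leg's tip, whose centre is $0.2k+o(k)$ below the top. So $T$ is covered by the $F$ upgraded balls and by $N-F$ further sets, which we call *tasks*. These are the territories and $o(k)$ balls of radius $r_0$. We keep the upgraded balls, and aim to cover the tasks with the other $k-F$ radii.

Deleting all legs leaves a tree with $o(k^2)$ vertices. By (NT2), we can therefore divide the legs into $o(k)$ *clusters*, so that the tops in each cluster are within $o(k)$ of one another.

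### 5.3 Bundles and ladders

For a vertex $v$ outside a leg $L$, let $\ell(L,v)$ be the number of vertices other than $v$ in the smallest subtree containing $L$ and $v$. Three legs form a *$w$-bundle* if some $v$ outside them has $\ell(L,v)\le w$ for each of the three. Below, a nonpositive bound on the number of vertices of a subtree means that it is empty.

**Lemma 5.2.** *Let three legs form a $w$-bundle at $v$, where $w=k+o(k)$, and let $0.99k\le r<k$. There is a ball of radius $r$ containing $B(v,0.8k)$ that covers two of the legs apart from one subtree (the first residue), and covers the third apart from another subtree (the second residue). We can arrange either of the following.*

(A) *The residues have at most $s$ and $4(w-r)$ vertices respectively, provided that two of the legs lie in a subtree with at most $2r+1+s$ vertices, where $s\le k/2$.*

(B) *Each residue has at most $2(w-r)$ vertices.*

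*Proof.* If $w\le r$, take $B(v,r)$. Assume $w>r$.

Suppose the greatest distance from $v$ to a vertex of one of the legs is $h$, and let $\tau<h$ be a positive integer. We claim that the vertices of this leg outside $B(v,\tau)$ span a subtree with at most
$$(w-\tau)+(w-h)\le2(w-\tau) \tag{5}$$
vertices. Let $t$ be the distance from $v$ to that subtree, so the subtree has at most $w-t+1$ vertices. If $t>\tau$, the claim follows. Otherwise the subtree branches at its vertex nearest $v$. One branch avoids a fixed path of length $h$ from $v$ into the leg, so $w\ge h+\tau+1-t$. This again gives the claim.

(A) Apply Lemma 2.3, with $\max(s,0)$ in place of $s$, to the subtree containing the two legs. Move the centre towards $v$ until it is within $w-r$ of $v$. All leg vertices are within $w$ of $v$, so none becomes uncovered. Apply (5) to the third leg with $\tau=2r-w$.

(B) Choose the leg with the least $h$. If $h\le r$, take $B(v,r)$ and apply (5) with $\tau=r$. Otherwise put the centre at distance $h-r$ from $v$, on the path to a farthest vertex of this leg. The ball contains $B(v,\tau)$ for $\tau=2r-h$. It covers the vertices of this leg beyond the centre. The other vertices of the leg are within $(h-r)+(w-h)\le\tau$ of $v$, so they are covered too. By (5) and the minimality of $h$, each other leg leaves at most $(w-\tau)+(w-h)=2(w-r)$ vertices. ∎

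The three tops are within $o(k)$ of $v$. So covering the first residue completes two territories, and covering the second completes the third.

Suppose we have $\Omega(k)$ disjoint $(k+o(k))$-bundles. Fix an integer $M=\Omega(k)$ that is at most $k/100$ and at most the number of bundles. For each
$$y\in\{0,\dots,M-1\}\setminus\{C,2C,\dots,FC\},$$
apply Lemma 5.2 with $r=k-1-y$ to a different bundle. The excluded values of $y$ correspond to the upgraded balls.

Suppose also that, for some integer $p=o(k)$, each first residue has at most $2(p+y)+1$ vertices. Cover it with radius $p+y$ if $p+y\ge0$; otherwise it is empty. We call this arrangement a *ladder with offset $p$*, and its part with index $y$ *rung $y$*.

A ladder completes $2(M-F)$ territories, two for each rung. The radii in $[0,p+M)$ that it does not use are *spare*. They are the integers in $[0,p)$ and the nonnegative numbers among $p+C,\dots,p+FC$.

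**Lemma 5.3.** *Given a ladder with offset $p$, it is impossible to complete $2(M-F)+(p+F-e)$ territories by using spare radii and reassigning the radii of at most one rung. In particular, $p+F-e>0$.*

*Proof.* Suppose it is possible. Count as finished the two territories of each intact rung and $o(k)$ further completed territories, so that at least $2M+p-F-e$ are finished. At most
$$N-F-(2M+p-F-e)=k-2M-p$$
tasks remain. This is the number of radii in the unused interval $[p+M,k-M)$. We finish with one radius per task.

First choose $\lfloor M/4\rfloor$ intact rungs with $y\le M/3$ whose third territory is unfinished. Their second residues have at most $4M/3+o(k)$ vertices. Cover them with the $\lfloor M/4\rfloor$ smallest radii of the interval.

Next, in each cluster that has unfinished legs, choose one or two of them so that an even number remain. Give the largest remaining radii to these $o(k)$ legs and to the $o(k)$ tasks that are not territories. In each case keep the centre of the original ball of radius $r_0$. These radii exceed $0.98k$, so they complete their tasks. They also cover the balls of radius $0.7k$ about the tops of all unfinished legs.

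It remains to cover legs, which we pair within clusters. Each pair lies within $o(k)$ of a path of length $2k+o(k)$. The remaining radii form an interval whose ends are $\Omega(k)$ and sum to $k+M/4+o(k)$. Pair these radii from the outside in. Each pair of radii covers a pair of legs. Thus $T$ is $k$-burnable, a contradiction. ∎

### 5.4 Finding bundles

Call two legs a *short pair* if they lie in a subtree with at most $2\lambda$ vertices. Their tops are then within $o(k)$ of each other.

Suppose there are $\Omega(k)$ disjoint short pairs. Match up pairs whose first legs lie in the same cluster. This gives $\Omega(k)$ disjoint $(k+o(k))$-bundles, each containing a short pair. Lemma 5.2(A) gives a ladder with offset $e-F$, contrary to Lemma 5.3.

So there is a family $\mathcal M$, consisting of all but $o(k)$ legs, that contains no short pair.

**Lemma 5.4.** *Let $x,u$ be integers with $1\le u\le x+1=O(\Lambda)$. Put $\nu=\min(u,(x+1)/2)$, and suppose $\nu\ge0.7F+\Omega(\Lambda)$. Then there are $\Omega(k)$ disjoint $(\lambda+2x)$-bundles, in each of which two legs lie in a subtree with at most $2(\lambda+u)$ vertices.*

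*Proof.* For $t\ge\lambda$, let $L^t$ be the leg $L$ extended upwards to have exactly $t$ vertices. Put $\kappa=\lambda+x+1$. For distinct $L,L'\in\mathcal M$, write $L\sim L'$ if their $\kappa$-extensions meet, and $L\approx L'$ if their $(\lambda+u)$-extensions meet. The second relation implies the first.

Suppose $L\sim L'$. Let $j$ be the lowest common ancestor of their tops, and put $a=\ell(L,j)$ and $a'=\ell(L',j)$. Then $a,a'\le\lambda+x$. Also $a+a'\ge2\lambda$, because the pair is not short. Let $v$ be the ancestor of $L$ with $\ell(L,v)=\lambda$. Then $d(v,j)=|a-\lambda|\le x$, so $\ell(L',v)\le\lambda+2x$. Moreover,
$$|L^\kappa\cup L'^\kappa|\ge\kappa+\max(a,a')\ge2\lambda+x+1. \tag{6}$$

Thus any three distinct legs with $L\approx L'$ and $L\sim L''$ form a bundle of the required kind. Suppose a maximal family of disjoint such triples has $o(k)$ members. Remove their legs from $\mathcal M$, leaving $m=(1-o(1))k$ legs. Among these, if $L\approx L'$, then neither is related by $\sim$ to a third leg. Consider the following sets:

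* $L^\kappa\cup L'^\kappa$, for each remaining pair with $L\approx L'$;
* $L^{\lambda+u}$, for each other remaining leg;
* an upward path with $\min(\rho,2\rho-\kappa)=k-O(\Lambda)$ vertices from each of the other $N-m=o(k)$ tips;
* the $F$ witness paths.

They are pairwise disjoint, by the preceding observation and Lemma 5.1(a)–(c). By Lemma 5.1(e), they use only $o(k)$ ray vertices. Counting vertices with (6), and using $N=k-e$, gives
$$\begin{aligned}k^2+o(k)&\ge m(\lambda+\nu)+(N-m)(k-O(\Lambda))+0.3kF\\&=Nk+k(e-F+\nu)+0.3kF-o(k\Lambda)\\&=k^2+k(\nu-0.7F)-o(k\Lambda).\end{aligned}$$
This contradicts the hypothesis on $\nu$. ∎

### 5.5 Completing the proof

We contradict Lemma 5.3 in three exhaustive cases.

**Case 1: $F\ge1$ and $|e|\le100F$.** Put $g=\lfloor F/5\rfloor$. Apply Lemma 5.4 with $x=2F$ and $u=F-g$, so that $\nu\ge0.8F$. We get $(k+e+3F)$-bundles, and Lemma 5.2(A) gives a ladder with offset $p=e-g$. We need $F-g$ more territories.

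There are at least $F$ rungs with $y<2F$. Their second residues have at most $4(e+5F)\le420F$ vertices. The $F-g$ numbers $p+Cj$ with $g<j\le F$ are at least $-101F+400F=299F$. So they are spare radii, and each covers one of these residues.

**Case 2: $|e|>100F$.** Apply Lemma 5.4 with $x=\lfloor|e|/50\rfloor$ and $u=x+1$. Here $F\le x$ and $\nu>|e|/100$. We get $(k+e+2x)$-bundles. With Lemma 5.2(B), both residues of rung $y$ have at most $2(e+2x+1+y)$ vertices. This gives a ladder with offset $p=e+2x+1$. We need $2x+1+F\le3x+1$ more territories.

There are at least $3x+1$ rungs with $y\le4x$. Their second residues have at most $2(e+6x+1)$ vertices. If $e<0$, these residues are empty. If $e>0$, use the pairs of radii
$$(e-i,\ 6x+i),\qquad i=0,\dots,3x .$$
These radii are spare, and they are distinct because $12x<e$. Each pair covers one residue, by Lemma 2.3 with $r=e-i$ and $s=2(6x+i)+1$. The lemma applies because $2s\le36x+2\le2e-6x+1\le2r+1$.

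**Case 3: $e=F=0$.** Now there are exactly $k$ tips, $\lambda=k$ and $\rho=k-O(1)$.

We first provide every tip with a leg. Take the sets $L^k$ for $L\in\mathcal M$, and an upward path with $2\rho-k$ vertices from each of the other $o(k)$ tips. These sets are disjoint, by Lemma 5.1(a) and the absence of short pairs. They contain $k^2-o(k)$ vertices, of which $o(k)$ are on the ray. So they miss only $h=o(k)$ vertices of $T$.

Let $z$ be a tip lying in no leg, and let $v$ be its ancestor at distance $k-h'$. Choose $h'=o(k)$ so that $h'\ge h+2(k-\rho)+2$ and $v$ is below the root. Then $v$ belongs to the set of $z$.

Suppose another tip lies below $v$. Follow its upward path until it first meets the set of $z$, at a vertex $j$. Let $z'$ be the tip of the last set visited before $j$. Then $j$ is at most $k+h$ above $z'$ and at most $k-h'$ above $z$. This contradicts Lemma 5.1(a).

So the descendants of $v$ meet no other set. Together with $v$, they form a leg with fewer than $k$ vertices whose only tip is $z$. Replace the task of $z$ by the territory of this leg, and make the leg a cluster by itself. Section 5.3 applies unchanged. We now have exactly $k$ disjoint legs, each with fewer than $k$ vertices.

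Lemma 5.4 with $x=0$ and $u=1$ gives $\Omega(k)$ disjoint $k$-bundles. Lemma 5.2(B) gives a ladder with offset $1$, in which both residues of rung $y$ have at most $2y+2$ vertices. We can choose the ladder to avoid any three given legs. Radius $0$ is spare, rung $0$ uses radii $k-1$ and $1$, and we need one more territory.

Suppose two legs lie in a subtree with at most $2k-1$ vertices. One ball of radius $k-1$ covers them. Its centre is within $o(k)$ of their tops, so it covers both territories. Use this ball in place of rung $0$. Radii $0$ and $1$ then cover the second residue of rung $1$, which has at most four vertices. This gains one territory.

Otherwise, replace each leg by a pendant path with the same number of vertices. The new tree has $k^2$ vertices, and the $k$ leaves ending these paths are at pairwise distance at least $2k-1$. The balls of radius $k-1$ about them are disjoint and have at least $k$ vertices each. So these balls are $k$-vertex paths that partition the vertex set. In each, only the end opposite the leaf can have an outside neighbour. These ends therefore induce a tree on $k$ vertices, and one of them, $v$, is adjacent to two others.

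Back in $T$, this gives three legs with
$$\ell(L_1,v)=k-1,\qquad\ell(L_2,v)=\ell(L_3,v)=k .$$
The ball $B(v,k-1)$ covers their territories, except for at most one vertex in each of $L_2$ and $L_3$. Cover those vertices with radii $0$ and $1$. Using these three balls in place of rung $0$ again gains one territory.

Every case contradicts Lemma 5.3. Both alternatives of Proposition 3.3 are therefore impossible, and Theorem 1 follows. ∎
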